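\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Hearing the shape of a doughnut:\\ quantum corrections at a waist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a round torus of revolution in $\R^3$ with a small hole is
determined by its Laplace spectrum among all closed oriented real analytic
surfaces. {\bf The second surface is not assumed to be symmetric, to be close
to the first, or to have non degenerate closed geodesics.} The result extends to
analytic surfaces of revolution which are mirror symmetric about a thin enough
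waist. The lengths of the closed geodesics do not detect the symmetry. The
quantum corrections at the waist do, because they are sums of squares.
\end{abstract}

\section{Introduction}

By a {\it surface} we mean a closed, oriented, real analytic Riemannian surface.
Its spectrum $(\lambda_j)$ is that of the Laplacian $\Delta\geq0$, with
multiplicities, and $K$ is its curvature. Closed geodesics are counted up to
orientation.

Take a surface of revolution $M$ with metric
\[ du^2+f(u)^2d\theta^2,\qquad \theta\in\R/2\pi\Z,\qquad f\ \text{even}. \]
It is a torus if $u\in\R/p\Z$ and $f>0$, and a sphere if $|u|\leq p/2$ and $f$
vanishes at the two ends. We call such an $M$ {\it symmetric}. The parallel
$\gamma=\{u=0\}$ is a closed geodesic of length $L=2\pi f(0)$. We call it a
{\it waist} if $K=-\mu^2$ along it, with $\mu>0$. The question studied here is:

\medskip
{\bf is $M$ determined by its spectrum among all surfaces, including those which
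have no symmetry?}
\medskip

Br\"uning and Heintze \cite{BH} determined mirror symmetric surfaces of
revolution within their own class. Zelditch \cite{Z1} did the same for analytic
spheres of revolution with one equator, under non degeneracy conditions and
without the mirror symmetry. He asked whether the rotational symmetry of the
second metric can be dispensed with. He also asked about the surfaces which his
hypotheses exclude, such as tori and surfaces with a hyperbolic waist.

Since then, Henheik, Kaloshin, Li and Vig \cite{HKLV} have proved that Liouville
tori are rigid under certain isospectral deformations. DeWitt, Durham, Marshall
Reber and O'Hare \cite{DDMO} have proved local spectral uniqueness for negatively
curved metrics with exponentially separated lengths. There are also special
metrics characterized by an extremal eigenvalue, such as the Klein bottle of
\cite{EGJ}. We know of no non flat torus in the literature which is determined
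among all analytic tori.

\begin{rem}{\bf The lengths of the closed geodesics do not suffice.}
Take the round torus $f(u)=R-\cos u$, $R>1$, and replace $du$ by $(1+v(u))du$,
with $v$ small, odd and $2\pi$-periodic. The action integrals
$\int(1-c^2/f^2)^{1/2}(1+v)\,du$ are taken over a period or over an interval
centred at $\pi$, so they do not depend on $v$. Neither do the lengths of the
closed geodesics. This is the classical construction of Zoll surfaces; see
\cite{Besse,AM}.
\end{rem}

We will use the hypothesis
\begin{quote}
(H) $\gamma$ is the only closed geodesic of length $\leq L$, and its double is
the only one of length $2L$,
\end{quote}
and the scale invariant number $\delta$ defined by
\[ \delta^2=\int_M\left(L^2K^2+L^6K^4+L^6(\Delta K)^2\right)dA. \]
It is small when the waist is thin compared with the scale on which $M$ bends.

\begin{theo}\label{main}
There is a universal constant $c_0>0$ with the following property. Let $M$ be a
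symmetric surface with a waist satisfying {\rm(H)}, and assume that
\[ \delta\leq c_0,\qquad \delta^3\leq c_0(\mu L)^2 . \]
Then every surface isospectral to $M$ is isometric to $M$.
\end{theo}

\begin{coro}\label{examples}
For small enough $\tau>0$, each of the following is determined by its spectrum
among all surfaces:
\begin{enumerate}
\item[(i)] the torus in $\R^3$ swept out by a unit circle whose centre is at
distance $R=1+\tau$ from the axis;
\item[(ii)] the torus $du^2+\tau^2f(u)^2d\theta^2$, where $f>0$ is any fixed even
analytic function on $\R/p\Z$ such that the minimum of $f$ is attained only at
$0$, $f''(0)>0$, and $2f(0)$ is not a critical value;
\item[(iii)] the peanut $dz^2/\psi+\psi\,d\theta^2$, $|z|\leq1$, where
$\psi=(1-z^2)(z^2+\tau^2(1-z^2))$.
\end{enumerate}
\end{coro}

The proof rests on a statement about one geodesic, in which nothing is assumed to
be small. We write $Z_r$ for the formal series of wave invariants of the $r$-th
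iterate of a closed geodesic. This series and the notion of strict stability are
recalled in Section \ref{sec:trace}.

\begin{theo}\label{germ}
Let $\gamma$ be the waist of a symmetric surface. Let $\gamma'$ be a strictly
stable primitive closed geodesic of any surface $M'$. If $\gamma$ and $\gamma'$
have the same length, the same $Z_1$ and the same $Z_2$, then a neighbourhood of
$\gamma$ has an isometric immersion into $M'$ which takes $\gamma$ to $\gamma'$.
\end{theo}

So two series in one variable determine a metric, which is a function of two
variables. A local uniqueness result follows.

\begin{coro}\label{local}
A symmetric metric with a waist satisfying {\rm(H)} has a $C^3$ neighbourhood in
which every analytic metric isospectral to it is isometric to it. This applies to
the round tori with $1<R<3/2$, in particular to the Clifford torus $R=\sqrt2$.
\end{coro}

Section \ref{sec:elliptic} gives a conditional result of the same kind for
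elongated convex surfaces.

The main idea comes from Colin de Verdi\`ere and Guillemin \cite{CG}. For a
potential well in dimension one, they found that the coefficient of $\hbar^2$ in
the quantum Birkhoff normal form is a positive multiple of the {\it square} of the
cubic Taylor coefficient. They then recovered the potential degree by degree,
playing the quantum terms against the classical ones. The motion transverse to a
closed geodesic is a one dimensional problem with periodic coefficients. We show
that the square becomes a sum of squares over all Fourier modes, and that at a
waist this happens in every degree. The quantum terms then force the metric to be
symmetric, and the classical terms determine its profile.

That the wave invariants carry the quantum normal form is due to Guillemin
\cite{G} and Zelditch \cite{Z2,Z3}. A formula for the first correction on a
surface is in \cite{Z2}. Our passage from the spectrum to a single geodesic,
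through heat invariants and geodesic loops, is modelled on the work of Hezari and
Zelditch on ellipses \cite{HZ}.

\section{Review of the trace formula}\label{sec:trace}

Let $\gamma$ be a primitive closed geodesic of length $L$, with arc length $x$,
and let $K(x)$ be the curvature along it. We say that $\gamma$ and its iterates
are {\it strictly stable} if $-\pa_x^2-K$ is positive definite on $L$-periodic
functions. Since the ground state is positive, one gets the same condition with
any multiple of $L$ as period.

By Floquet theory \cite{MW}, the Jacobi equation then has positive solutions
$e_\pm$ with $e_\pm(x+L)=e^{\pm\mu L}e_\pm(x)$ and $\mu>0$. We normalize their
Wronskian to be $2\mu$ and write
\begin{equation}\label{floquet}
e_\pm=w\,e^{\pm\mu s},\qquad w(x+L)=w(x),\qquad ds=w^{-2}dx,\qquad s(x+L)=s(x)+L.
\end{equation}
When $K$ is constant, $K=-\mu^2$, $w=1$, and we take $s=x$.

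The quantum monodromy operator $\mathcal M$ continues microlocal solutions of
$(\hbar^2\Delta-1)U=0$ once around $\gamma$. If the $r$-th iterate is non
degenerate, then
\[ \Tr\mathcal M^r\sim e^{irL/\hbar}Z_r, \]
where $Z_r$ is a formal series in $\hbar$. It depends only on the germ of the
metric at $\gamma$. In the strictly stable case its leading term is
$1/(2\sinh(r\mu L/2))$.

We use two facts about the wave trace \cite{DG}, the second one in the form given
by Sj\"ostrand and Zworski (\cite[Theorem 1]{SZ}, \cite[\S2]{ISZ}). First, its
singularities at $t>0$ lie at lengths of closed geodesics. Second, assume that all
closed geodesics of length $T$ are non degenerate. If $\chi$ is a cut-off equal to
$1$ near $T$, with small enough support, then as $k=1/\hbar\to+\infty$
\begin{equation}\label{trace}
\sum_j\int\chi(t)e^{it(k-\sqrt{\lambda_j})}dt\ \sim
\sum_{rL_\gamma=T}\frac{2}{ir}\,\frac{d}{dk}\left(e^{ikT}Z_r(\gamma)\right).
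\end{equation}
The sum is over primitive geodesics $\gamma$ and integers $r\geq1$, and the factor
$2$ counts the two orientations. When the sum has a single term, (\ref{trace})
determines $Z_r$.

\section{The transversal Hamiltonian}

Extend the arc length parametrization of $\gamma$ holomorphically. This gives
coordinates $(x,y)$, $x\in\R/L\Z$, on an immersed annulus, in which
$\gamma=\{y=0\}$ and the metric is
\[ \rho\,(dx^2+dy^2),\qquad \rho=1+\sum_{m\geq2}\rho_m(x)y^m . \]
One has $\rho_2=-K$ and $\rho_3=-\frac13\pa_yK$, evaluated on $\gamma$. For a
symmetric surface, $\rho$ is an even function of $y$ alone.

Put $\ep=i\hbar$ and let $\eta$ be dual to $y$. As in \cite{CG}, we work with Weyl
symbols which are formal series in $(y,\eta,\ep)$, graded by giving degree $1$ to
$y$ and $\eta$ and degree $2$ to $\ep$. The Moyal product $\star$ respects this
grading. The coefficients are $L$-periodic in $x$.

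Microlocally near $\gamma$, we factor
\[ \hbar^2D_x^2+\hbar^2D_y^2-\rho=(\hbar D_x+1-\hat H)(\hbar D_x-1+\hat H). \]
Here $\hat H(x)$ acts in $y$, and its principal symbol is $1-\sqrt{\rho-\eta^2}$.
The factorization amounts to
\begin{equation}\label{riccati}
2H=\eta^2+1-\rho+H\star H+\ep\,\pa_xH ,
\end{equation}
which determines the Taylor series $H=H_2+H_3+\cdots$ degree by degree. We find
$H_2=\frac12(\eta^2+Ky^2)$. Since $H_2\star H_2=H_2^2+\frac14\ep^2K$, the next
terms are
\begin{equation}\label{H34}
H_3=-\tfrac12\rho_3y^3,\qquad
H_4=-\tfrac12\rho_4y^4+\tfrac12H_2^2+\tfrac14\ep\,(\pa_xK)y^2+\tfrac18\ep^2K .
\end{equation}

The first factor is elliptic on $\gamma$. The microlocal solutions are therefore
the functions $e^{ix/\hbar}v$ with $\ep\,\pa_xv=\hat Hv$. If $U(x)$ is the
propagator of this equation, then $Z_r=\Tr U(rL)$.

\section{Two Gaussian lemmas}

Let $\gamma$ be strictly stable, and put
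\[ \Gamma_r=\frac{\coth(r\mu L/2)}{2\mu},\qquad \sigma_r=\sech^2(r\mu L/2),
\qquad \nu_n=\frac{2\pi n}{L}. \]
Note that $\mu^2\sigma_r\Gamma_r^2=\mu^2\Gamma_r^2-\frac14$. Let $\phi_r$ be the
$rL$-periodic function given on $[0,rL]$ by
\[ \phi_r(s)=\frac{\cosh\mu(s-rL/2)}{\cosh(r\mu L/2)} . \]

Let $U_0$ be the propagator of $H_2$. For a symbol $P$, write
$P[x]=U_0(x)^{-1}\hat P(x)U_0(x)$. Define
\[ \langle A\rangle=\Tr(U_0(rL)A)\,/\,\Tr U_0(rL). \]
Inside the brackets, factors are ordered with the larger values of $x$ on the
left. Semicolons denote cumulants.

\begin{lemm}\label{wick}
{\rm(a)} The functional $\langle\cdot\rangle$ obeys Wick's rule, and
\[ \langle y[x]\,y[x']\rangle=\ep\,\Gamma_r\,w(x)w(x')\,\phi_r(s(x)-s(x')). \]
If $P$ is homogeneous of degree $2N$ in $(y,\eta)$, then $\langle P[x]\rangle$ is
$(\ep\Gamma_r)^N$ times an $L$-periodic function which does not depend on $r$.

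{\rm(b)} Put $W=H-H_2$. Then
\[ Z_r=\frac{\exp\sum_{j\geq1}z_{r,j}\ep^j}{2\sinh(r\mu L/2)}, \]
where
\begin{equation}\label{dyson}
\sum_{j\geq1}z_{r,j}\ep^j=\sum_{q\geq1}\frac1{q!\,\ep^q}\int_{[0,rL]^q}
\langle W[x_1];\dots;W[x_q]\rangle\,dx .
\end{equation}
Terms of $W$ of degrees $n_1,\dots,n_q$ contribute only to the index $j$ such that
$2j=\sum(n_i-2)$.
\end{lemm}

\begin{proof}
(a) The operator $y[x]$ solves the Jacobi equation, and its derivative is
$\eta[x]$. So $y[x]=e_+(x)A_++e_-(x)A_-$, where $[A_+,A_-]$ is a scalar multiple
of $\ep$ and $U_0(rL)^{-1}A_\pm U_0(rL)=e^{\pm r\mu L}A_\pm$. Cyclicity of the
trace gives
\[ (1-e^{\pm r\mu L})\langle A_\pm B\rangle=\langle[A_\pm,B]\rangle , \]
from which Wick's rule follows by induction on the number of factors.

The two point function is $rL$-periodic in $x$ and solves the Jacobi equation for
$x\neq x'$. At $x=x'$ its derivative jumps by $[\hat\eta,\hat y]=-\ep$. By
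(\ref{floquet}), the stated expression is the unique function with these
properties.

In particular $\langle A_\pm^2\rangle=0$ and
$\langle A_+A_-+A_-A_+\rangle=\ep\Gamma_r$. Weyl ordered polynomials involve only
these symmetrized contractions, which gives the last assertion of (a).

(b) Iterate Duhamel's formula for $U$, starting from $U_0$. All the terms,
including the remainders, are integrals of Fourier integral operators whose
canonical maps have the linear part of $U_0(rL)$ at the origin. This fixed point
is non degenerate, so stationary phase applies, and a factor of degree $n$ gains
$\hbar^{n/2}$ in the trace. The Duhamel series therefore gives the asymptotic
expansion of $Z_r$. Taking the logarithm replaces moments by cumulants. Each
contraction carries one factor $\ep$, whence the rule for $j$.
\end{proof}

Define polynomials $F_l(\nu,\sigma)$ in $\sigma$ by $F_{-1}=F_0=0$ and
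\begin{equation}\label{F}
(\nu^2+l^2\mu^2)F_l=l+l(l-1)\mu^2\sigma F_{l-2},\qquad l\geq1 .
\end{equation}
Their coefficients are non negative, and $F_l$ is not constant if $l\geq3$.

\begin{lemm}\label{square}
Let $m\geq3$, let $V(x)$ be real and $L$-periodic, and write
$Vw^{m+2}=\sum_nV_ne^{i\nu_ns}$. If $m$ is even, assume that $V_0=0$. Then
\[ \frac1{2\ep^2}\iint_{[0,rL]^2}\langle(Vy^m)[x];(Vy^m)[x']\rangle\,dx\,dx'
=\tfrac12\,\ep^{m-2}\,rL\,\Gamma_r^{m-1}\,\Phi_V(\sigma_r), \]
where
\[ \Phi_V(\sigma)=\sum_n|V_n|^2\sum_lN_{m,l}F_l(\nu_n,\sigma),\qquad
N_{m,l}=\binom ml^2l!\,\big((m-l-1)!!\big)^2, \]
and $l\geq1$ runs through $m,m-2,\dots$. If $V\neq0$, then {\bf $\Phi_V$ is
strictly increasing for $\sigma\geq0$}.
\end{lemm}

\begin{proof}
There are $N_{m,l}$ pairings in which exactly $l$ contractions join the two
factors. In the variable $s$, each of them contributes to the double integral
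\[ (\ep\Gamma_r)^m\,rL\sum_n|V_n|^2\int_0^{rL}\phi_r^l\cos(\nu_ns)\,ds . \]
On $]0,rL[$ we have $\phi_r''=\mu^2\phi_r$ and
$\phi_r'^2=\mu^2(\phi_r^2-\sigma_r)$. At $0$, $\phi_r=1$ and $\phi_r'$ jumps by
$-1/\Gamma_r$. Hence, on $\R/rL\Z$,
\[ (\phi_r^l)''=l^2\mu^2\phi_r^l-l(l-1)\mu^2\sigma_r\phi_r^{l-2}
-l\,\Gamma_r^{-1}\delta_0 . \]
So the numbers $\Gamma_r\int\phi_r^l\cos(\nu_ns)ds$ satisfy the recursion
(\ref{F}). The one with $l=0$ vanishes for $n\neq0$, and it is needed only when
$m$ is even. The formula follows. The term $l=m$ gives the strict monotonicity.
\end{proof}

\section{The first correction}\label{sec:first}

Let $\bar K$ be the mean of $K$ along $\gamma$, and write
$w^5\pa_yK=\sum_n\beta_ne^{i\nu_ns}$.

\begin{theo}\label{first}
We have $z_{r,1}=rL(a\Gamma_r^2-b)$, where $a$ and $b$ do not depend on $r$, and
\begin{equation}\label{b}
8b=-\bar K+\sum_n\frac{|\beta_n|^2}{(\nu_n^2+\mu^2)(\nu_n^2+9\mu^2)} .
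\end{equation}
Moreover $8b\geq\mu^2$, with equality if and only if $K=-\mu^2$ and $\pa_yK=0$ all
along $\gamma$.
\end{theo}

The number $b$ is the coefficient of $\hbar^2$ in the Weyl symbol of the quantum
normal form, and the term $n=0$ corresponds to the square found in \cite{CG}. We
will not need this interpretation.

\begin{proof}
The contributions to $z_{r,1}$ come from one factor $H_4$ or from two factors
$H_3$. We go through the terms of (\ref{H34}).

By Lemma \ref{wick}(a), the quartic part of $H_4$ gives $rL\Gamma_r^2$ times a
constant. The term $\frac18\ep^2K$ gives $rL\bar K/8$. The term in $\pa_xK$ gives
a multiple of $\int_0^L(\pa_xK)w^2dx$. This integral is zero, as one sees by
integrating over a period the equation
$h'''+4Kh'+2(\pa_xK)h=0$ satisfied by $h=w^2=e_+e_-$.

For the two factors $H_3$, apply Lemma \ref{square} with $m=3$ and
$V=\frac16\pa_yK$. Here $N_{3,1}=9$, $N_{3,3}=6$, and
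\[ F_1=\frac1{\nu^2+\mu^2},\qquad
F_3=\frac3{\nu^2+9\mu^2}+\frac{6\mu^2\sigma}{(\nu^2+\mu^2)(\nu^2+9\mu^2)} . \]
Substitute $\mu^2\sigma_r\Gamma_r^2=\mu^2\Gamma_r^2-\frac14$. We get
$rL\Gamma_r^2$ times a constant, together with $-rL/8$ times the sum in
(\ref{b}). This proves the formula.

The periodic function $\zeta=e_+'/e_+$ has mean $\mu$ and satisfies the Riccati
equation $\zeta'+\zeta^2+K=0$. So $-\bar K$ is the mean of $\zeta^2$, and
\begin{equation}\label{mean}
-\bar K\geq\mu^2,
\end{equation}
with equality if and only if $K$ is constant.
\end{proof}

\section{The induction on the degree}\label{sec:induction}

We now prove Theorem \ref{germ}. Let $\rho^0(y)$ and $\rho(x,y)$ be the conformal
factors at $\gamma$ and $\gamma'$. The leading term of $Z_1$ shows that $\gamma'$
has exponent $\mu$. Since $\Gamma_1^2\neq\Gamma_2^2$, the two geodesics have the
same $b$, and $8b=\mu^2$ for $\gamma$. By Theorem \ref{first}, $\rho_2=\mu^2$ and
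$\rho_3=0$. From now on $w=1$ and $s=x$.

Let $\tilde\rho(y)$ be the average of $\rho$ over the group generated by the
translations in $x$ and by $y\mapsto-y$. Write
\[ \rho-\tilde\rho=c(x)y^m+O(y^{m+1}),\qquad
\tilde\rho-\rho^0=d\,y^{2N}+O(y^{2N+2}), \]
with $c\not\equiv0$ and $d\neq0$. We set $m=\infty$ or $N=\infty$ if the
corresponding difference vanishes. We know that $m\geq4$ and $N\geq2$, and $c$ has
mean zero if $m$ is even. We must show that $m=N=\infty$.

\begin{itemize}
\item {\bf From $\rho^0$ to $\tilde\rho$.}
By (\ref{riccati}), $H$ changes by $-\frac12d\,y^{2N}$ plus terms of higher
degree. By Lemma \ref{wick}, $z_{r,j}$ is unchanged for $j<N-1$, and
\begin{equation}\label{linear}
z_{r,N-1}(\tilde\rho)-z_{r,N-1}(\rho^0)=-\tfrac12(2N-1)!!\;d\;rL\,\Gamma_r^{N}.
\end{equation}

\item {\bf From $\tilde\rho$ to $\rho$.}
Consider the family $\tilde\rho+\tau(\rho-\tilde\rho)$. By (\ref{riccati}) and
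induction on the degree, the coefficient of $\tau^i$ in $H$ starts in degree
$\geq im$. The coefficient of $\tau$ starts with $Vy^m$, where $V=-c/2$. Each
$z_{r,j}$ is a polynomial in $\tau$.

The linear term of this polynomial is zero. Indeed, $Z_r$ is invariant under the
group above, and the group fixes $\tilde\rho$. So the linear term is an invariant
linear functional of $\rho-\tilde\rho$, and $\rho-\tilde\rho$ has average zero.

Next, a term of $W$ of degree $n$ which carries $\tau^i$, $i\geq1$, has
$n-2\geq i(m-2)$, with equality only for the term $\tau Vy^m$. A term without
$\tau$ has $n-2\geq1$. By Lemma \ref{wick}(b), the powers $\tau^i$ with $i\geq2$
do not occur in $z_{r,j}$ for $j<m-2$. For $j=m-2$, they come only from two
factors $\tau Vy^m$. So $z_{r,j}$ is unchanged for $j<m-2$, and Lemma
\ref{square} gives
\begin{equation}\label{quadratic}
z_{r,m-2}(\rho)-z_{r,m-2}(\tilde\rho)=\tfrac12\,rL\,\Gamma_r^{m-1}\Phi_V(\sigma_r).
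\end{equation}
\end{itemize}

Suppose that $j=\min(N-1,m-2)$ is finite. By hypothesis
$z_{r,j}(\rho)=z_{r,j}(\rho^0)$ for $r=1,2$. If $j<m-2$, then (\ref{linear}) gives
$d=0$, a contradiction. If $j=m-2$, we divide by $\frac12rL\Gamma_r^{j+1}$ and
obtain
\begin{equation}\label{constant}
\Phi_V(\sigma_r)=\begin{cases}(2N-1)!!\;d&\text{if }N-1=j,\\
0&\text{if }N-1>j.\end{cases}
\end{equation}
The right hand side does not depend on $r$. But $\sigma_1>\sigma_2>0$ and $\Phi_V$
is strictly increasing, so this is again a contradiction.

Hence $\rho$ and $\rho^0$ have the same Taylor series in $y$, and they are equal
by analyticity. \hfill$\square$

\section{Getting the two traces from the spectrum}

A surface isospectral to $M$ could have degenerate closed geodesics, or several of
the same length whose contributions cancel. We now rule this out and prove Theorem
\ref{main}. The letters $C$ and $C_1$ denote universal constants.

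\subsection{Short geodesic loops}

Let $S(t)=\sum_j\sin(t\sqrt{\lambda_j})/\sqrt{\lambda_j}$. This distribution
depends only on the spectrum.

\begin{lemm}\label{loops}
Assume that $K\leq\kappa$ and $0<T<\pi/\sqrt\kappa$. Then $S$ is bounded near $T$
if and only if all closed geodesics of length $T$ are strictly stable. If there is
a closed geodesic of length $T$, then $S$ is not continuous at $T$.
\end{lemm}

\begin{proof}
Fix $T<T_1<\pi/\sqrt\kappa$. Each exponential map is a local diffeomorphism on the
ball of radius $T_1$. Let $\mathcal L$ be the set of tangent vectors $v$ with
$|v|<T_1$ such that $\exp v$ is the base point of $v$. It is a smooth surface, and
its projection to the base is a local diffeomorphism.

Construct Hadamard's parametrix on each tangent ball and push it forward by
$\exp$, as in \cite{Berard}. For $0<t<T_1$ this gives
\[ S(t)=\frac1{2\pi}\int_{\mathcal L}\Theta(v)^{-1/2}(t^2-|v|^2)_+^{-1/2}\,dA
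+\text{a continuous function}, \]
where $\Theta>0$ is the Jacobian of $\exp$. The integrand is non negative.

Off the zero section, $\ell=|v|$ is a smooth function on $\mathcal L$. Its
critical points form circles, one for each oriented closed geodesic. Near $t=T$,
the complement of a neighbourhood of the critical points of level $T$ contributes
a smooth function.

Along a critical circle of level $T$, use the coordinates $(x,y)$. By the second
variation formula, $\pa_y^2\ell(x,0)$ is the index form of the Jacobi field on
$[x,x+T]$ which equals $1$ at both ends. This field is orthogonal, for the index
form, to the functions vanishing at both ends. On those functions the form is
positive definite. So $\pa_y^2\ell(x,0)>0$ for all $x$ if the geodesic is strictly
stable, and $\pa_y^2\ell(x,0)\leq0$ for all $x$ otherwise.

In the first case the circle is isolated. By the Morse lemma, its contribution is
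bounded and has a positive jump at $T$.

In the second case, take $t=T+\tau$ with $\tau>0$ small. There are constants
$c,c'>0$ such that $0<t-\ell\leq c'(\tau+y^2)$ for $|y|\leq c\tau^{1/3}$. The
contribution is then at least a positive multiple of $\log(1/\tau)$. As the
integrand is non negative, nothing can cancel it.
\end{proof}

\subsection{A bound on the curvature}

Write $\Tr e^{-t\Delta}\sim\sum_{j\geq0}a_jt^{j-1}$. The coefficients $a_0$ and
$a_1$ give the area and the Euler characteristic. Moreover
\[ a_2=\frac1{60\pi}\int K^2,\qquad
a_4=\int\left(\alpha_1(\Delta K)^2+\alpha_2K^2\Delta K+\alpha_3K^4\right), \]
with universal constants $\alpha_i$ and $\alpha_1\neq0$ \cite{OPS}. Put
$E=a_2+|a_4|$.

\begin{lemm}\label{curvature}
There is a constant $C_1$ such that, if $S$ is continuous on $]0,1[$ and
$C_1E^{1/2}<1$, then $\max|K|\leq C_1E^{1/2}$.
\end{lemm}

\begin{proof}
Let $\lambda^2=\max(1,\max|K|)$. By Lemma \ref{loops}, no closed geodesic is
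shorter than $1/\lambda$. By Klingenberg's lemma, the injectivity radius is at
least $1/(2\lambda)$.

Multiply the metric by $\lambda^2$. This does not increase $E$. The new surface
has $|K|\leq1$ and injectivity radius $\geq1/2$. With $L^2$ norms,
\[ \|\Delta K\|^2\leq C\left(|a_4|+\|K\|\,\|\Delta K\|+\|K\|^2\right), \]
so that $\|(1+\Delta)K\|\leq CE^{1/2}$.

On such a surface the heat kernel is at most $C(1+1/t)$ on the diagonal
\cite{CLY}. So the kernel of $(1+\Delta)^{-2}=\int_0^\infty te^{-t}e^{-t\Delta}dt$
is at most $C$ on the diagonal. By the Cauchy--Schwarz inequality, the new surface
satisfies $\max|K|\leq C_1E^{1/2}<1$. If $\lambda$ were larger than $1$, this
maximum would equal $1$. Hence $\lambda=1$.
\end{proof}

\subsection{There is only one waist}

Let $M$ be as in Theorem \ref{main}, scaled so that $L=1$, and let $M'$ be
isospectral to it. By (H), $S$ is smooth on $]0,1[$. Also $E\leq C\delta^2$. If
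$c_0$ is small, Lemma \ref{curvature} gives $|K|\leq\kappa:=C\delta$ on both
surfaces, and
\begin{equation}\label{small}
\kappa\leq1,\qquad \kappa^{3/2}<8\mu .
\end{equation}

Since $2<\pi/\sqrt\kappa$, Lemma \ref{loops} applies to $M$ and $M'$ for all
$T\leq2$. It shows that $M'$ has no closed geodesic of length $<1$, and that its
closed geodesics of lengths $1$ and $2$ are strictly stable. In particular they
are finite in number.

Let $\mu_i$ be the exponents of those of length $1$, and $\mu'_j$ the exponents of
the primitive ones of length $2$. By (\ref{mean}), all these exponents are
$\leq\sqrt\kappa$. The leading terms of (\ref{trace}) at $T=1$ and $T=2$ give
\[ \sum_i\frac1{\sinh(\mu_i/2)}=\frac1{\sinh(\mu/2)},\qquad
\sum_i\frac1{\sinh\mu_i}+\sum_j\frac2{\sinh\mu'_j}=\frac1{\sinh\mu}. \]
The first identity implies $\mu_i\geq\mu$. Combining the two, and using
$1-\sech t\leq t^2/2$, we get
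\[ \sum_j\frac2{\sinh\mu'_j}
=\sum_i\frac{\sech(\mu/2)-\sech(\mu_i/2)}{2\sinh(\mu_i/2)}\leq\frac{\kappa}{8\mu}. \]
Any term on the left is at least $\kappa^{-1/2}$. By (\ref{small}), there is no
such term. The middle sum has non negative terms, so every $\mu_i$ equals $\mu$.
The first identity then shows that there is exactly one index $i$.

Thus $M'$ has exactly one closed geodesic $\gamma'$ of length $1$. It is primitive
and strictly stable, and its double is the only closed geodesic of length $2$. By
(\ref{trace}), $\gamma$ and $\gamma'$ have the same $Z_1$ and $Z_2$, and Theorem
\ref{germ} applies.

\subsection{From the waist to the whole surface}\label{sec:global}

A local isometry between complete analytic surfaces extends to an isometry of
their universal covers \cite[Ch.~VI, \S6]{KN}. The surfaces $M$ and $M'$ have the
same Euler characteristic, so the proof is complete for spheres.

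Suppose that they are tori. Then $M'=\R^2/\Lambda$, where $\Lambda$ acts freely by
orientation preserving isometries of $d u^2+f(u)^2d\theta^2$. By the Gauss--Bonnet
formula, $K$ is a non constant function of $u$. An isometry therefore preserves
the lines $u=$ const and their orthogonal trajectories. Since $f$ is periodic, it
follows that the elements of $\Lambda$ have the form
\[ (\theta,u)\mapsto\pm(\theta,u)+(\alpha,\beta),\qquad f(\pm u+\beta)=f(u). \]
The minus sign would give a fixed point. By (H), $\beta\in p\Z$.

As $\gamma'$ is primitive, the elements with $\beta=0$ are generated by
$(2\pi,0)$. As the areas are equal, $\Lambda$ is generated by $(2\pi,0)$ and some
$(\alpha,p)$.

It remains to show that there is no twist. Let $P_n(t,u,u')>0$ be the heat kernel
of $-f^{-1}\pa_uf\pa_u+n^2f^{-2}$ on $L^2(\R,f\,du)$. Separation of variables gives
the absolutely convergent sum
\[ \Tr e^{-t\Delta_{M'}}=\sum_{n,j\in\Z}e^{inj\alpha}
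\int_0^pP_n(t,u,u+jp)f(u)\,du . \]
The heat trace of $M$ is the same sum with $\alpha=0$. Equality forces
$e^{i\alpha}=1$, so $M'$ is isometric to $M$. Theorem \ref{main} is proved.
\hfill$\square$

\section{The examples}

\begin{lemm}\label{H}
Hypothesis {\rm(H)} holds under the following three conditions: $0$ is the only
critical point of $f$ with value $\leq f(0)$; $2f(0)$ is not a critical value; and
$2L<\min(p,2\pi/\sqrt{\max K})$.
\end{lemm}

\begin{proof}
The first two conditions take care of the parallels and their iterates. A closed
geodesic which meets a pole, or winds in $u$, has length $\geq p$. Along any other
closed geodesic, $u$ is periodic and non constant. The normal component $f\dot u$
of the Killing field is then a non zero Jacobi field with two zeros in a period.
By Sturm's comparison theorem, the length is $\geq2\pi/\sqrt{\max K}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
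(i) Here $f=R-\cos u$ and $K=1-R/f\leq1$, and the critical values of $f$ are
$R\pm1$. Lemma \ref{H} applies as soon as $R<3/2$. For $R=1+\tau$, we have
$L=2\pi\tau$ and $(\mu L)^2=4\pi^2\tau$. On $[-\pi,\pi]$, $f$ is comparable to
$\tau+u^2$ and $f'^2\leq Cf$. So $|K|\leq C/f$ and $|\Delta K|\leq C/f^2$, and
\[ \delta^2\leq C\tau^2\int f^{-1}du+C\tau^6\int f^{-3}du\leq C\tau^{3/2}. \]
Thus $\delta^3=O(\tau^{9/4})$, which is $o((\mu L)^2)$.

(ii) The functions $K$ and $\Delta K$ do not depend on $\tau$, while $L$ and the
area are proportional to $\tau$. Lemma \ref{H} applies for small $\tau$. We have
$\delta^3=O(\tau^{9/2})$, and $(\mu L)^2$ is a fixed positive multiple of
$\tau^2$.

(iii) The metric is analytic at the poles, because $\psi/(1-z^2)=1$ there. The
area is $4\pi$, and $K=-\psi''/2$ and $\Delta K=-(\psi K')'$ are bounded uniformly
in $\tau$. We have $L=2\pi\tau$, $\mu^2=1-2\tau^2$ and $p\geq2$. The other
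critical value of $f=\sqrt\psi$ tends to $1/2$. So Lemma \ref{H} applies, and
$\delta=O(\tau)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
The geodesic $\gamma$ and its double are non degenerate. By compactness and the
implicit function theorem, a $C^3$ close metric has a single closed geodesic
$\gamma'$ of length near $L$, and its double is the only one of length near $2L$.
This geodesic is primitive. It is strictly stable because $K<0$ along it.

If the two metrics are isospectral, the singularity at $L$ shows that $\gamma'$
has length $L$, and (\ref{trace}) gives the same $Z_1$ and $Z_2$. We conclude by
Theorem \ref{germ} and Section \ref{sec:global}. Hypothesis (H) for $1<R<3/2$ was
checked above.
\end{proof}

\section{The case of an elliptic equator}\label{sec:elliptic}

An elliptic closed geodesic is described by (\ref{floquet}) with $\mu=i\omega$,
$\omega>0$. We call $\omega L$ its {\it rotation angle}, not reduced modulo
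$2\pi$. We now need all the iterates, so we must assume that their lengths are
simple.

\begin{theo}
Let $M$ be a symmetric sphere with $K=\omega^2$ along $\gamma$, where
$0<\omega L<\pi/2$ and $\omega L/\pi$ is irrational. Let $M'$ be isospectral to
$M$, with a primitive elliptic closed geodesic $\gamma'$ of length $L$ and
rotation angle less than $\pi$. Assume that, for every $r$, the $r$-th iterates of
$\gamma$ and $\gamma'$ are the only closed geodesics of length $rL$ on $M$ and
$M'$. Then $M'$ is isometric to $M$.
\end{theo}

The condition on $\omega L$ holds for the prolate spheroids whose ratio of axes is
irrational and less than $1/4$.

\begin{proof}
The leading term of $Z_1$ is $1/(2i\sin(\omega L/2))$, so the two rotation angles
are equal. All iterates are then non degenerate, and all the $Z_r$ agree. The
formulas of Lemmas \ref{wick} and \ref{square} and of Theorem \ref{first} remain
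valid with $\mu=i\omega$. No denominator vanishes, by irrationality. Only the two
arguments involving signs have to be replaced.

{\it The first correction.} The denominators in (\ref{b}) are positive because
$3\omega<\nu_1$. Since $0<\omega L<\pi$, the value $0$ lies in the first band of
$-\pa_x^2-K$ \cite{MW}. It is thus the lowest eigenvalue on functions with Floquet
multiplier $e^{i\omega L}$. The test function $e^{i\omega x}$ gives
$\bar K\leq\omega^2$, with equality only if $K$ is constant. As before,
$\rho_2=\mu^2$ and $\rho_3=0$.

{\it The induction.} Equation (\ref{constant}) now holds for all $r$, and
$\sigma_r$ takes infinitely many values. So the polynomial $\Phi_V$ is constant.
For $l\equiv m$ mod $2$ and $2j+1\leq l\leq m$, put
\[ \Sigma_{l,j}=\sum_n|V_n|^2\prod_{i=0}^j\frac1{\nu_n^2-(l-2i)^2\omega^2}. \]
By (\ref{F}), the coefficient of $\sigma^j$ in $\Phi_V$ is
\[ \mu^{2j}\sum_lN_{m,l}\frac{l!}{(l-2j-1)!}\,\Sigma_{l,j}. \]
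Moreover, $\Sigma_{l-2,j}-\Sigma_{l,j}$ is a constant multiple of
$\Sigma_{l,j+1}$.

We argue by descending induction on $j\geq1$. If all the $\Sigma_{l,j+1}$ vanish,
or if there are none, then $\Sigma_{l,j}$ does not depend on $l$. The weights in
the last sum are positive, so $\Sigma_{l,j}=0$.

It follows that $\Sigma_{3,1}=0$ if $m$ is odd, and $\Sigma_{4,1}=0$ if $m$ is
even. In both sums every $|V_n|^2$ has a positive coefficient, because
$4\omega<\nu_1$. So $V=0$, a contradiction. Hence $\rho=\rho^0$, and we conclude
as in Section \ref{sec:global}.
\end{proof}

\section{Open problems}

\begin{itemize}
\item {\bf Can the second surface be merely smooth?}
The wave invariants see only the Taylor series along the waist, so we need
analyticity to leave it. It would be enough to know that a smooth surface
isospectral to an analytic one is analytic.

\item {\bf Can one hear every round doughnut?}
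Theorem \ref{germ} holds for all $R>1$. What we lack for a large hole is a way to
exclude cancellations, on the second surface, between closed geodesics of
different Morse indices.

\item {\bf Is the mirror symmetry needed?}
Without it, $b$ need not be at its minimum. The sum of squares in (\ref{b}) can
then be shared among the Fourier modes in many ways, and our argument does not
start.
\end{itemize}

\end{document}
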